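\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{oss}[prop]{Remark}
\newtheorem{ass}[prop]{Setting}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}_\epsilon}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A Milnor--Wood inequality for pseudoholomorphic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Milnor--Wood inequality for measured laminations by pseudoholomorphic curves in closed almost complex four-manifolds, with no assumption of transverse regularity. If there are no compact leaves, the associated cycle has square zero, and the degree of its normal bundle is at most half the absolute value of its Euler characteristic. As applications, we exclude such laminations on monotone manifolds and we show that embedded curves of bounded curvature have index sublinear in their area.
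\end{abstract}

\maketitle

\section{Introduction}

Let $(X,J)$ be a closed almost complex four-manifold, with canonical class $K_X=-c_1(X,J)$, and let $\LL\subset X$ be a compact lamination whose leaves are $J$-holomorphic curves. An invariant transverse measure $\nu$ defines a closed positive current $T$ (see \cite{Sul}), an Euler characteristic $\chi(\nu)$ and a degree $e(\nu)$ of the normal bundle. They are related by
$$K_X\cdot T=-\chi(\nu)-e(\nu).$$
Such laminations appear as limits of closed curves of large area, and in the study of entire curves in almost complex tori begun by Bangert \cite{Ban}.

When $\LL$ is part of a smooth foliation and has no compact leaves, there are two classical constraints. Hurder and Mitsumatsu \cite{HM} proved that $T^2=0$. Moreover, the derivative of the holonomy makes the normal bundle flat along the leaves, so that the argument of Milnor and Wood \cite{Mil,Woo} bounds $e(\nu)$ by $-\chi(\nu)/2$. Both arguments use transverse regularity, while the holonomy of a general lamination need not be Lipschitz, even if $J$ is integrable. This is the difficulty met by Forn{\ae}ss and Sibony \cite{FS} in their study of laminations of the projective plane, and Kaufmann's extension \cite{Kau} of the first constraint to holomorphic laminations assumes that they are transversally Lipschitz. Our main result is that both constraints hold in general.

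\begin{thm}\label{thm:main}
Let $\LL$ be a compact lamination by $J$-holomorphic curves, without compact leaves, in a closed almost complex four-manifold $(X,J)$. Then, for every invariant transverse measure $\nu$:
\begin{enumerate}
\item $T^2=0$;
\item $e(\nu)\le -\chi(\nu)/2$ or, equivalently, $K_X\cdot T\ge -\chi(\nu)/2$.
\end{enumerate}
\end{thm}

No taming form is required. The substantial assertion is (2). The normal bundle carries no flat structure, and one cannot simply replace the linear group by the group of homeomorphisms of the plane, whose Euler class is unbounded by a result of Calegari \cite{Cal}.

The number $2e(\nu)+\chi(\nu)$ is the average index of the normal Cauchy--Riemann operator of the leaves. The core of the paper is Theorem \ref{thm:index}, which says that a positive index forces a definite amount of self-intersection. For closed curves it reads as follows. Fix a Hermitian metric on $X$, and say that a curve is \emph{$\Lambda$-immersed} if it is immersed with second fundamental form of norm at most $\Lambda$.

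\begin{thm}\label{thm:curves}
For all $\Lambda,a>0$ there is $c>0$ with the following property. If $\Sigma$ is a closed connected $\Lambda$-immersed $J$-holomorphic curve of genus $g\ge1$ and area $A$, and
$$g-1-K_X\cdot\Sigma\ge aA,$$
then $\Sigma^2\ge cA^2$.
\end{thm}

We give two applications. The first concerns the existence of laminations.

\begin{cor}\label{cor:monotone}
In Theorem \ref{thm:main} one has $K_X\cdot T\ge0$, with equality only if $\chi(\nu)=0$. In particular, if $c_1(X,J)$ is the class of a symplectic form taming $J$, then every compact $J$-holomorphic lamination with a nonzero invariant transverse measure has a compact leaf.
\end{cor}

This applies to every tame almost complex structure on $\CC P^2$. The second application involves the Gromov seminorm $\|\cdot\|_1$ on $H_2(X,\mathbb R)$.

\begin{cor}\label{cor:gromov}
Let $\Sigma_k$ be closed connected $\Lambda$-immersed $J$-holomorphic curves of genera $g_k\ge1$ and areas $A_k\to\infty$. Suppose that $\Sigma_k^2=o(A_k^2)$, as is always the case for embedded curves. Then
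$$g_k-1\le K_X\cdot \Sigma_k+o(A_k),$$
and every limit $\alpha$ of the classes $[\Sigma_k]/A_k$ satisfies $\|\alpha\|_1\le 4K_X\cdot\alpha$.
\end{cor}

The last inequality is related to Li's question \cite[Section 4]{Li}. It asks whether, on a minimal K\"ahler surface with $p_g>0$, every class of positive square and positive canonical degree is symplectic. If the inequality could be extended to the classes of square zero in the closure of the cone of symplectic forms with canonical class $K_X$, ball quotients would give a negative answer. We do not prove such an extension and we do not settle Li's question: our method needs the bound on the curvature (see Remark \ref{oss:limit}).

Let us describe the proof of (2). If the index is positive, there is a random Jacobi field $\xi$ along the leaves which vanishes on a net. The leaves displaced by the real multiples $t\xi$ are nearly holomorphic, so they cross $T$ nearly positively. Since $T^2=0$, they hardly cross it at all. On the other hand they are pinned at the zeros of $\xi$, and we show that then a thin tube around the leaves contains very little of the mass of $T$, less than a pigeonhole argument allows. The main point is that the Jacobi equation is only real linear, so that complex multiples of $\xi$ cannot be used. We replace the usual round Thom form by one concentrated near a segment. This is in the spirit of the Lelong--Jensen formula, and random sections are used much as in the work of Shiffman and Zelditch \cite{SZ}.

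Section \ref{sec:prelim} collects facts on measured laminations and their tubular neighbourhoods. In Section \ref{sec:square} we prove that $T^2=0$. The Jacobi field and the auxiliary functions are constructed in Section \ref{sec:fields} and used in Section \ref{sec:index} to prove Theorem \ref{thm:index}. The statements above are deduced in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

The Hermitian metric on $X$ is fixed throughout. The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{Laminations: notation and basic results}

We allow laminations which are only immersed.

\begin{defn}
A \emph{measured $J$-lamination} consists of a compact lamination $\LL$ by Riemann surfaces without compact leaves, a continuous map $u:\LL\to X$ which is a $J$-holomorphic immersion on each leaf, and a nonzero invariant transverse measure $\nu$. Its current is $T(\varphi)=\int u^*\varphi\,d\nu$, and its \emph{mass} is $\int dA\,d\nu$, where $dA$ is the induced area form.
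\end{defn}

By compactness the leaves are $\Lambda$-immersed for some $\Lambda$. They are complete, and by elliptic regularity they have bounded geometry, with bounds depending only on $X$, $J$, the metric and $\Lambda$. If the mass is one, the trace measure of $T$ satisfies
\begin{equation}\label{eq:density}
\|T\|(B(y,s))\le Cs^2 .
\end{equation}
We write $N$ for the normal bundle of the leaves, and $\chi(\nu)$, $e(\nu)$ for the integrals of the first Chern forms of $T\LL$ and $N$. Thus $\chi(\nu)+e(\nu)=-K_X\cdot T$.

When doing analysis on a leaf, we always replace it by its holonomy cover. A \emph{random} object on the leaves is a measurable assignment, to each holonomy cover, of a probability law invariant under deck transformations. If the mass is one, the \emph{mean} of a random function $f$ is $\langle f\rangle=\int\mathbb E f\,dA\,d\nu$. Random measures and $2$-forms have means in the same way. Invariance of $\nu$ is equivalent to the mass transport principle: for a random kernel $k\ge0$, the functions $x\mapsto\int k(x,y)\,dA(y)$ and $x\mapsto\int k(y,x)\,dA(y)$ have the same mean. It implies Stokes' formula
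\begin{equation}\label{eq:stokes}
\langle d\beta\rangle=0
\end{equation}
for every random $1$-form $\beta$ such that $|\beta|$ and $|d\beta|$ have finite mean.

We use two results of Connes \cite{Con} (see also \cite{MS}). First, for a leafwise elliptic operator $D$, the mean trace density of the projection onto the $L^2$ kernel of $D$, minus that for $D^*$, is the integral of the usual index form. For a real linear Cauchy--Riemann operator on $N$, with traces taken over $\mathbb R$, this is
$$\operatorname{ind}(\nu):=2e(\nu)+\chi(\nu)=-2K_X\cdot T-\chi(\nu).$$
Second, $\chi(\nu)\le0$, because there are no compact leaves.

\subsection{Tubes and smoothing}\label{ssec:tubes}

There are $w_0>0$ and a map $E$ from the disc bundle $\{|w|<w_0\}\subset N$ to $X$ which extends $u$, is a local diffeomorphism over each leaf, and is $J$-holomorphic on each fibre (see \cite[Lemma 5.4]{Tau}). The disc in each fibre is constructed from the point and the normal line only, so all bounds are uniform. We call the disc bundle the \emph{tube}, and we pull back $J$ and the metric to it.

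Let $z$ be a holomorphic coordinate on a disc of fixed size in a leaf, and let $w$ be the coordinate of a unitary frame of $N$. For a complex valued $1$-form $\lambda$ and a $J$-complex tangent line of the tube, we denote by $\lambda^{0,1}$ the antilinear part of the restriction of $\lambda$ to the line. Unless otherwise stated, norms of forms are norms of their restrictions to the plane under consideration.

\begin{lem}\label{lem:tube}
There is a real linear Cauchy--Riemann operator $D$ on $N$, locally $Dw=(w_{\bar z}+B(w))\,d\bar z$, such that on every complex line of the tube
$$|(dz)^{0,1}|\le C|w||dz|,\qquad |(dw+B(w)\,d\bar z)^{0,1}|\le C|w|^2|dz|.$$
\end{lem}
\begin{proof}
The fibres are holomorphic, so $J(v_1,v_2)=(jv_1,\beta v_1+iv_2)$ in the coordinates $(z,w)$. The zero section is holomorphic, so $j=i+O(|w|)$ and $\beta=\beta_1(w)+O(|w|^2)$, with $\beta_1$ real linear in $w$. The identity $J^2=-1$ shows that $\beta_1(w)$ is antilinear in $v_1$. Define $B$ by $\frac i2\beta_1(w)v_1=-B(w)\bar v_1$. Since $(dz)^{0,1}=\frac12(v_1+ijv_1)$ and $(dw)^{0,1}=\frac i2\beta v_1$, both estimates follow. The operator $D$ is globally defined, being the linearization of the equation of $J$-holomorphic graphs.
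\end{proof}

Solutions of $D\xi=0$ are called \emph{Jacobi fields}. By the similarity principle, a nonzero Jacobi field has isolated zeros.

We will regularize $T$ by averaging over small diffeomorphisms. Fix vector fields $V_1,\dots,V_l$ spanning $TX$ at every point. Push $T$ forward by the time one flow of $\sum a_iV_i$, and average over $(a_i)$ with a smooth bump function at scale $\epsilon$. The result is a smooth closed $2$-form $T_\epsilon$ in the class of $T$. By construction
$$\int T_\epsilon\wedge\varphi=\int\varphi(P)\,d\mu_\epsilon(P),$$
where $\mu_\epsilon$ is a positive measure on oriented tangent planes, each of which is within $C\epsilon$ of a complex line. If the mass is one, then by \eqref{eq:density} the projection of $\mu_\epsilon$ to $X$ gives mass at most $Cs^2$ to balls of radius $s$, and it has density $\epsilon^{-2}\theta_\epsilon$ with $\theta_\epsilon\le C$. Moreover $\theta_\epsilon\to0$ in $L^1(X)$, as the total mass is bounded.

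We pull back $\mu_\epsilon$ to the tube. For a random function $f$ on the tangent planes of the tube, such as a $2$-form, we let $\II(f)$ be the mean of the push-forward of $f\mu_\epsilon$ to the leaves.

\begin{lem}\label{lem:smoothing}
\begin{enumerate}
\item If $P'$ is within $C\epsilon$ of the complex line $P$, then
$$\tfrac i2\lambda\wedge\bar\lambda\,(P')\ge -C|\lambda^{0,1}|_P^2-C\epsilon^2\|\lambda\|^2,$$
where $\|\lambda\|$ is the norm of $\lambda$ on the whole tangent space.
\item If $\Psi\ge0$ is a random function on the tube whose integral over the fibres has finite mean, then $\epsilon^2\II(\Psi)\to0$ as $\epsilon\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The plane $P'$ is complex for a structure within $C\epsilon$ of $J$. For this structure, the left hand side is a positive multiple of $|\lambda^{1,0}|^2-|\lambda^{0,1}|^2$.

(2) We have $\epsilon^2\II(\Psi)=\int_X\psi\,\theta_\epsilon$, where $\psi\in L^1(X)$ is the averaged push-forward of $\Psi$. The functions $\theta_\epsilon$ are bounded and tend to zero in measure.
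\end{proof}

\section{Self-intersection of embedded laminations}\label{sec:square}

In this section we prove Theorem \ref{thm:main}(1). We use a Thom form whose radius at each point is adapted to the transverse measure. The substitute for Lipschitz holonomy is the following variant of Schottky's theorem.

\begin{lem}\label{lem:schottky}
For every $C_1$ there is $C_2$ with the following property. Let $f$ be a smooth function on the disc $\{|z|<2\}$ which omits $0$ and $1$, and assume that $|f_{\bar z}|\le C_1|f|$. If $|f|\le C_1$ at one point of $\{|z|\le1\}$, then $|f|\le C_2$ on all of $\{|z|\le1\}$.
\end{lem}
\begin{proof}
Solving $b_{\bar z}=f_{\bar z}/f$ by the Cauchy transform, we write $f=e^bF$, with $F$ holomorphic and nowhere zero and $b$ bounded in $C^{1/2}$. It suffices to show that the functions $F$ form a normal family. If not, by Zalcman's lemma \cite{Zal} suitable rescalings of them converge to a nonconstant entire function without zeros, while the rescalings of $b$ converge to a constant. The rescalings of $f$ then converge to a nonconstant entire function without zeros, which takes the value $1$ by Picard's theorem. It does so with positive local degree, hence some $f$ takes the value $1$, a contradiction.
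\end{proof}

\begin{prop}\label{prop:square}
If $u$ is injective, then $T^2=0$.
\end{prop}
\begin{proof}
We may assume that $\LL$ is the support of $\nu$. Since there are no compact leaves, $\nu$ has no atoms.

Over a disc $\Delta$ of fixed size centred at $x\in\LL$, and over a larger concentric disc, the nearby plaques are disjoint graphs of sections $w_y$ with bounded derivatives. Here $y$ runs in a local transversal. By Lemma \ref{lem:tube} we have $|\partial_{\bar z}w_y|\le C|w_y|$. Thus each $w_y$ other than the zero section can be written as $e^{H_y+b_y}$, with $H_y$ holomorphic and $b_y$ uniformly bounded. Applying Lemma \ref{lem:schottky} to $w_y/w_{y'}$, we get
\begin{equation}\label{eq:order}
|w_y|\le C_1|w_{y'}|\text{ at one point of }\Delta\quad\Longrightarrow\quad |w_y|\le C_2|w_{y'}|\text{ on }\Delta .
\end{equation}

For small $p>0$ let
$$r_p(x)=\min\{r:\ \nu\{y:|w_y(x)|\le r\}\ge p\}.$$
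By compactness $r_p$ is bounded below by a positive constant for fixed $p$, and $r_p\to0$ uniformly as $p\to0$. Choose a graph $w_*$ with $|w_*(x)|=r_p(x)$. By \eqref{eq:order}, $r_p\le C|w_*|$ on $\Delta$. If $x'\in\Delta$ and $w_*'$ is chosen in the same way for $x'$, then $|w_*(x)|=r_p(x)\le C|w'_*(x)|$. Using \eqref{eq:order} again, $|w_*(x')|\le Cr_p(x')$. Hence
$$|\log r_p-\re H_*|\le C\quad\text{on }\Delta,$$
with $C$ independent of $p$.

Mollify $\log r_p$ along the leaves with a fixed radial kernel in finitely many holomorphic charts, and patch the results by a partition of unity. Radial mollification preserves harmonic functions. We therefore obtain a leafwise smooth function $\phi$ such that $\phi-\re H_*$ is bounded in $C^3$ on a smaller disc, uniformly in $p$.

Give $N$ the metric $e^{-2\phi}|w|^2$ and the unitary connection $\nabla-2\partial\phi$. In the local frame $e^{H_*}$ the metric, its inverse, the connection form and the curvature are bounded uniformly in $p$. Let $\Theta$ be the associated Thom form, with a fixed profile, supported in $\{|w|\le e^{\phi}\}$. Its push-forward to $X$, integrated against $\nu$, is a continuous closed $2$-form in the class of $T$. So $T^2$ is computed, by means of a partition of unity on $\LL$, from the local expressions
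$$\int\Big(\int w_y^*\Theta\Big)\,d\nu(y).$$

By \eqref{eq:order}, a graph $w_y$ meeting the support of $\Theta$ satisfies $|w_y|\le C|w_*|$. Then $v=e^{-H_*}w_y$ and $v_{\bar z}$ are bounded, so $\nabla v$ is bounded in $L^2$ on a smaller disc. On that disc $\int|w_y^*\Theta|\le C$. We conclude that
$$|T^2|\le C\sup_x\nu\{y:|w_y(x)|\le Cr_p(x)\}.$$
The right hand side tends to zero with $p$, because $\nu$ has no atoms.
\end{proof}

\section{Pinned Jacobi fields and barriers}\label{sec:fields}

In this section and in the next one we work in the following situation.

\begin{ass}\label{set}
The triple $(\LL,u,\nu)$ is a measured $J$-lamination of mass one, with $\Lambda$-immersed leaves. The measure $\nu$ is ergodic and $\operatorname{ind}(\nu)\ge a>0$. Constants may depend on $X$, $J$, the metric, $\Lambda$ and $a$, but not otherwise on the lamination.
\end{ass}

\subsection{A Jacobi field vanishing on a net}

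\begin{prop}\label{prop:field}
There are a constant $R$, a random subset $Z$ of the leaves and a random Jacobi field $\xi$ such that:
\begin{enumerate}
\item $Z$ is $R$-separated and $2R$-dense;
\item $\xi$ vanishes on $Z$, and almost surely it is not identically zero;
\item the function $Q(x)=\sup_y e^{-\dist(x,y)}(|\xi|+|\nabla\xi|)(y)$ satisfies $\langle Q^k\rangle\le C_k$ for all $k$;
\item the set $S$ of points $x$ such that $|\xi|\ge c$ on $B(x,c)$ satisfies $\langle 1_S\rangle\ge c$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a sequence of independent Poisson processes on the leaf. At each stage, keep the points of the current process whose distance from its other points, and from all points kept earlier, is at least $R$. Almost surely the union $Z$ satisfies (1). A complete noncompact surface of bounded geometry has balls of radius $R/2$ with area at least $cR$. By mass transport, the counting measure of $Z$ has mean at most $C/R$.

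Let $V$ be the real Hilbert space of $L^2$ Jacobi fields. By the index theorem, its mean trace density is at least $a$. Evaluation on $Z$ is a bounded operator $V\to\ell^2(Z,N)$, with kernel $V_Z$. Let $U$ be the partial isometry in its polar decomposition. Then $U^*U$ is the projection onto the orthogonal complement of $V_Z$ in $V$, and $UU^*\le1$. Mass transport, applied to the squared norm of the kernel of $U$, shows that $U^*U$ and $UU^*$ have the same mean trace. Hence the mean trace density of $V_Z$ is at least $a-2C/R$. We fix $R$ so large that this is at least $a/2$.

The probability that $V_Z\ne0$ is constant along leaves, so by ergodicity it is a positive constant. Conditioning on this event can only increase the mean trace density. Thus we may assume that $V_Z\neq0$ almost surely.

Let $\xi=\sum\gamma_n\xi_n$, where $(\xi_n)$ is an orthonormal basis of $V_Z$ and the $\gamma_n$ are independent standard real Gaussian variables. Its law does not depend on the basis. By elliptic estimates $\sum|\xi_n(x)|^2\le C$. So the series converges locally, and the $C^1$ norm of $\xi$ on a unit ball has uniformly bounded moments of all orders. This gives (2). It also gives (3), because the area of balls grows at most exponentially. Finally $\langle|\xi|^2\rangle\ge a/2$, so (4) follows from (3) and the Paley--Zygmund inequality.
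\end{proof}

\subsection{Two subharmonic functions}

We normalize $d^c$ so that $dd^cf=\Delta f\,dA$ on a surface. The first function lives on the leaves and has poles on $Z$. Put $\ell=\min(1,\dist(\cdot,Z))$.

\begin{lem}\label{lem:h}
For every $M\ge1$ there are $\rho_0\in(0,1]$ and a random function $\Phi\ge1$, smooth outside $Z$, such that
$$c\,\ell^{-1/4}\le\Phi\le C\ell^{-1/4},\qquad |\nabla\Phi|\le C\Phi/\ell,\qquad|\Delta\Phi|\le C\Phi/\ell^2,$$
and such that, for $0<\rho\le\rho_0$, the functions $q=\rho\Phi$ and $h=\log(1+q)$ satisfy
\begin{equation}\label{eq:h}
\Delta h\ge\tfrac M8\,q(1+q)\quad\text{outside }Z.
\end{equation}
Here $c$, $C$ and $\rho_0$ depend on $M$.
\end{lem}
\begin{proof}
Let $k$ be equal to $\dist(\cdot,Z)^{-1/4}$ near $Z$, cut off at a fixed radius smaller than the injectivity radius. Then $\Delta k-Mk\ge c_0\ell^{-9/4}-C_0$.

For small $\ell_1>0$, let $0\le\beta\le1$ be a smooth function of $\ell$ which equals $1$ where $\ell\le\ell_1/2$ and $0$ where $\ell\ge\ell_1$. Put $f=(M+1-\Delta)^{-1}\beta$. This function is bounded together with its derivatives. The resolvent kernel is bounded below at bounded distance and $Z$ is $2R$-dense, so $f\ge c_1\ell_1^2$ with $c_1$ independent of $\ell_1$. Set $L=(C_0+1)/(c_1\ell_1^2)$ and $\Phi=k+Lf$. Then $\Phi\ge1$ and
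$$\Delta\Phi-M\Phi=\Delta k-Mk+Lf-L\beta\ge c_0\ell^{-9/4}-L\beta\ge\tfrac{c_0}2\ell^{-9/4},$$
provided $\ell_1$ is small, since $L$ has order $\ell_1^{-2}$. Fix such an $\ell_1$.

The stated bounds on $\Phi$ are clear, and $\Delta\Phi\ge M\Phi+c\Phi^4$. As $\Delta\log k$ is bounded near $Z$, we also have
$$\Phi\Delta\Phi-|\nabla\Phi|^2\ge-C\ell^{-5/4}\ge-C\Delta\Phi.$$
Therefore, for small $\rho$,
$$(1+q)^2\Delta h=\rho\Delta\Phi+\rho^2(\Phi\Delta\Phi-|\nabla\Phi|^2)\ge\tfrac\rho2\Delta\Phi\ge\tfrac M2(q+q^4).$$
We conclude using $1+q^3\ge(1+q)^3/4$.
\end{proof}

The second function lives on $\CC$, with coordinate $\tau$. Fix a smooth even probability density $\varphi$ on $\mathbb R$, supported in $[-1,1]$ and nonincreasing on $[0,1]$. For $0<b\le1$ set
$$\sigma=\frac{2\pi}b\,\varphi(\re\tau)\,\varphi(\im\tau/b)\,\tfrac i2\,d\tau\wedge d\bar\tau .$$

\begin{lem}\label{lem:G}
There is a smooth function $G\ge0$ on $\CC$ with $dd^cG=\sigma$ and
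\begin{gather*}
\log(1+|\tau|)-C\le G\le\log(1+C|\tau|+Cb),\\
|\nabla G|\le C/(1+|\tau|),\qquad \min(|\im\tau|,1)\le C(G+b),
\end{gather*}
where $C$ is independent of $b$.
\end{lem}
\begin{proof}
Let $G_0(\tau)=\int(\log|\tau-t|-\log|t|)\varphi(t)\,dt$. Since $\varphi$ is smooth, $|\nabla G_0|\le C/(1+|\tau|)$, and $G_0=\log|\tau|+O(1)$ at infinity. The function $G_0$ increases strictly with $|\im\tau|$. On the real axis it increases strictly with $|\tau|$, by the monotonicity of $\varphi$. So $G_0>0$ outside the origin. Its one-sided normal derivative along the real axis is $\pi\varphi$, so $G_0\ge c|\im\tau|$ near the origin. Thus $G_0$ satisfies all the estimates with $b=0$. Take $G(\tau)=\int G_0(\tau-ibt)\varphi(t)\,dt$, which differs from $G_0$ by at most $Cb$.
\end{proof}

\section{Positive index and self-intersection}\label{sec:index}

The aim of this section is to prove the following result.

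\begin{thm}\label{thm:index}
In Setting \ref{set} we have $T^2\ge c$, where $c>0$ depends only on $X$, $J$, the metric, $\Lambda$ and $a$.
\end{thm}

Let $\xi$, $Z$, $Q$ be as in Proposition \ref{prop:field}, and let $\Phi$ be as in Lemma \ref{lem:h}, for an $M$ to be chosen later. For $0<r\le1$ we measure the mass of $T$ near the leaves by
$$m_\epsilon(r)=\II\big(1_{\{|w|<r|\xi|\Phi\}}\,\Phi^2|dz|^2\big),\qquad m(r)=\limsup_{\epsilon\to0}m_\epsilon(r).$$
Here $|dz|$ stands for the norm of the projection to the leaf, restricted to the given plane. We will compare a lower bound and an upper bound for $m$.

\subsection{The lower bound}

\begin{lem}\label{lem:mass}
The quantities $m_\epsilon(r)$ are bounded. For every fixed $c'>0$, the part of the tube over $\{Q>c'r^{-1/2}\}$ contributes $O(r^5)$ to them, uniformly in $\epsilon$. Moreover $m(r)\ge cr^2$ for small $r$.
\end{lem}
\begin{proof}
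Consider the region $\{|w|<r|\xi|\Phi\}$ over a small ball centred at $x$. As $\xi$ vanishes on $Z$, we have $|\xi|\le CQ(x)\ell$ there. The part of the region where $\ell$ is comparable to $2^{-j}$ thus lies in a ball of radius $C(1+Q(x))2^{-3j/4}$, and on this part $\Phi^2\le C2^{j/2}$. Summing over $j$, the contribution of the region is at most $C(1+Q(x))^2$. Since $\log Q$ is Lipschitz, the first two assertions follow from Proposition \ref{prop:field}(3).

For the last one, partition the bundle of complex tangent lines of $X$ into at most $Cr^{-4}$ cells. We require each cell to have diameter less than $c_2r$ in $X$ and less than $c_2$ in the directions, for a small constant $c_2$. Let $a_i$ be the mean of the indicator function of the points of $S$ whose tangent line lies in the $i$-th cell. Then $\sum a_i\ge c$, and $T$ has mass at least $a_i$ in the $i$-th cell.

If $x$ is such a point, a neighbourhood of the cell lifts to the region $\{|w|<r|\xi|\Phi\}$. Its lift projects into $B(x,Cc_2r)$, and its planes satisfy $|dz|\ge c$. By mass transport and the Cauchy--Schwarz inequality,
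$$m(r)\ge cr^{-2}\sum a_i^2\ge cr^2.\qedhere$$
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:decay}
For a suitable choice of $M$, there are constants $\kappa\in(0,1)$, $r_0>0$ and $C$ such that
$$m(\kappa r)\le\kappa^4m(r)+C\max(T^2,0)+Cr^5\qquad\text{for }r\le r_0.$$
\end{prop}
\begin{proof}
We use parameters $\rho\le\rho_0$, $b\le\rho$ and $r$, and we put $\delta=r^{1/2}$. We always assume that $r$ is small in terms of $M$ and $b$. In this proof the constants $c$, $C$ do not depend on $M$, $\rho$, $b$, $r$, while $C_M$ may depend on $M$. We write $\mathcal E$ for any term of the form $O(r^5)+o(1)$, where the first constant may depend on $M,\rho,b$, and $o(1)$ tends to zero with $\epsilon$ when all other parameters are fixed.

We split the proof in four steps.

\smallskip\noindent\emph{Step 1: coordinates.}
Let
$$\eta=\frac{r\xi}{\max(1,\delta Q)}.$$
This is a Lipschitz section with $|\nabla\eta|\le C\delta$ and $|\eta|\le C\delta\ell$. Where $\delta Q<1$ it equals $r\xi$ and is a Jacobi field, and everywhere $|D\eta|\le C|\eta|$. Outside the zeros of $\eta$ we define $\tau$ by $w=\tau\eta$. With $q$ and $h$ as in Lemma \ref{lem:h}, put
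$$U_\rho=\{G(\tau)<h\},\qquad I(\rho)=\II(1_{U_\rho}\Phi^2|dz|^2).$$
By Lemma \ref{lem:G}, on $U_\rho$ we have
\begin{equation}\label{eq:size}
1+|\tau|\le C(1+q),\qquad |w|\le C\delta\ell(1+q)\le C_M\delta .
\end{equation}
In particular $U_\rho$ lies in the tube. If $b\le c\rho$, then $U_\rho$ contains $\{|\tau|<c_3\rho\Phi\}$. By Lemma \ref{lem:mass},
\begin{equation}\label{eq:compare}
m_\epsilon(c_3\rho r)-\mathcal E\le I(\rho)\le m_\epsilon(C_3r),
\end{equation}
for constants $c_3\le1$ and $C_3\ge2$.

Where $\eta$ is a Jacobi field we have $\eta_{\bar z}=-B(\eta)$, hence
$$\eta\,d\tau=\big(dw+B(w)\,d\bar z\big)-(\im\tau)\big(B(i\eta)-iB(\eta)\big)\,d\bar z-\tau\eta_z\,dz .$$
By Lemma \ref{lem:tube}, on complex lines
\begin{equation}\label{eq:tau}
|(d\tau)^{0,1}|\le C\big(|\im\tau|+\delta|\tau|^2\big)|dz| .
\end{equation}

Over $\{\delta Q\ge1\}$ the same holds with an additional term $C|\tau||dz|$. In each inequality below this term costs at most a multiple of $\Phi^2|dz|^2$, with a factor independent of $r$ and $\epsilon$, on a subset of $\{|w|<C_3r|\xi|\Phi\}$. By Lemma \ref{lem:mass} its contribution is of type $\mathcal E$.

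We will derive our inequalities on complex lines and then integrate them against $\mu_\epsilon$. By Lemma \ref{lem:smoothing}(1), the error is at most a multiple of $\epsilon^2\II(\Psi)$, where
$$\Psi=1_{\{|\tau|\le C_3\Phi\}}\big(\ell^{-2}+(1+|\tau|)^{-2}\|d\tau\|^2\big).$$
The area element of a fibre is comparable to $|\eta|^2$ times that of the $\tau$-plane, and $\|d\tau\|\le C(1+|\tau|)/|\eta|$. So the integral of $\Psi$ over a fibre is at most $C\Phi^2$, which has finite mean. By Lemma \ref{lem:smoothing}(2), this error is also of type $\mathcal E$.

\smallskip\noindent\emph{Step 2: the displaced leaves hardly cross $T$.}
Let $F(x,\tau)=E(\tau\eta(x))$. For $\tau$ in the support of $\sigma$, the map $F(\cdot,\tau)$ is homotopic to $u$ through maps with bounded derivatives. By \eqref{eq:stokes}, the pull-back of $T_\epsilon$ by this map has mean $T^2$. Integrating in $\tau$, we get
$$\II(\sigma)=2\pi T^2.$$
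The fibres over the isolated zeros of $\eta$ do not affect this computation, because $T_\epsilon$ is smooth.

On the support of $\sigma$ we have $|\im\tau|\le b$ and $|\tau|<2$. Thus \eqref{eq:tau} gives, on complex lines,
$$\sigma\ge-\frac Cb(b+\delta)^2|dz|^2\ge-Cb|dz|^2 .$$
It follows that the positive part of $\sigma$, as a function on planes, satisfies
\begin{equation}\label{eq:cross}
\II(\sigma^+)\le2\pi T^2+Cb\,m_\epsilon(C_3r)+\mathcal E .
\end{equation}

\smallskip\noindent\emph{Step 3: integration by parts.}
Put $s=h-G$ and $g=\min(\max(s,0),1)$. Let $\vartheta=d^ch-d^cG$, where the two forms are pulled back from the leaf and from the $\tau$-plane respectively. Then
$$d(g\vartheta)=1_{\{0<s<1\}}\,ds\wedge\vartheta+g\,\Delta h\,dA-g\sigma .$$
Integrate $F^*T_\epsilon\wedge g\vartheta$ over the $\tau$-planes. By \eqref{eq:size} and $|\nabla h|\le C_M/\ell$, the resulting $1$-form on the leaves is bounded for fixed $\epsilon$, and its differential has finite mean norm. In particular there is no boundary term at $Z$, and \eqref{eq:stokes} gives
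\begin{equation}\label{eq:parts}
\II\big(1_{\{0<s<1\}}\,ds\wedge\vartheta\big)+\II(g\,\Delta h\,dA)=\II(g\sigma)\le\II(\sigma^+).
\end{equation}

We estimate the two terms on the left. We have $ds\wedge\vartheta=\frac i2\lambda\wedge\bar\lambda$, where $\lambda=2(h_z\,dz-G_\tau\,d\tau)$. By Lemma \ref{lem:tube} and \eqref{eq:tau},
$$|\lambda^{0,1}|\le C\big(|\nabla h||w|+|\nabla G||\im\tau|+\delta|\nabla G||\tau|^2\big)|dz| .$$
On $U_\rho$, the first and third terms in the bracket are at most $C_M\delta(1+q)$, by \eqref{eq:size}. By Lemma \ref{lem:G}, the second is at most $C(G+b)\le C(q+b)$. Since $C_M\delta\le b\le\rho\le\min(q,1)$, we obtain $|\lambda^{0,1}|\le Cq|dz|$. Hence
$$ds\wedge\vartheta\ge-Cq^2|dz|^2\quad\text{on }U_\rho ,$$
and it is essential that this constant does not depend on $M$.

On complex lines $dA\ge c|dz|^2$, so the second integrand in \eqref{eq:parts} is nonnegative. On $U_{\rho/2}$ we have
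$$s\ge\log\frac{1+q}{1+q/2}\ge\frac q{2(1+q)},$$
and the same lower bound holds for $g$. By \eqref{eq:h}, $g\,\Delta h\,dA\ge cMq^2|dz|^2$ on $U_{\rho/2}$. As $q=\rho\Phi$, inequality \eqref{eq:parts} becomes
$$cM\rho^2I(\rho/2)\le C\rho^2I(\rho)+\II(\sigma^+)+\mathcal E .$$
We now fix $M$ so large that, together with \eqref{eq:cross}, this gives
\begin{equation}\label{eq:step}
I(\rho/2)\le\tfrac1{32}I(\rho)+C\rho^{-2}\big(\max(T^2,0)+b\,m_\epsilon(C_3r)\big)+\mathcal E .
\end{equation}

\smallskip\noindent\emph{Step 4: iteration.}
Put $\rho_n=2^{-n}\rho_0$ and $\kappa=c_3\rho_n/C_3$. Since $\kappa^4$ is a fixed multiple of $16^{-n}$, we can choose $n$ such that $2\cdot32^{-n}\le\kappa^4$.

Apply \eqref{eq:step} with $\rho=\rho_0,\dots,\rho_{n-1}$, using the same $b$ each time. We choose $b\le c\rho_n$ so small that the terms containing $b$ add up to at most $32^{-n}m_\epsilon(C_3r)$. By \eqref{eq:compare}, for all small $r$,
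$$m_\epsilon(c_3\rho_nr)\le\kappa^4m_\epsilon(C_3r)+C\rho_n^{-2}\max(T^2,0)+\mathcal E .$$
Letting $\epsilon\to0$ and replacing $C_3r$ by $r$, we obtain the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Put $r_j=\kappa^jr_0$. Iterating Proposition \ref{prop:decay} and using Lemma \ref{lem:mass}, we find
$$cr_j^2\le m(r_j)\le Cr_j^4+C\max(T^2,0)$$
for all large $j$. Choosing $j$ with $Cr_j^2\le c/2$, we get a positive lower bound for $T^2$ which depends only on the constants allowed in Setting \ref{set}.
\end{proof}

\section{The Milnor--Wood inequality and applications}\label{sec:app}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertion (1) is Proposition \ref{prop:square}. Assertion (2) is linear in $\nu$, so by ergodic decomposition we may assume that $\nu$ is ergodic, of mass one. By (1) and Theorem \ref{thm:index}, the index $2e(\nu)+\chi(\nu)$ cannot be positive.
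\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:monotone}]
The first claim follows from Theorem \ref{thm:main}(2) and $\chi(\nu)\le0$. If $c_1(X,J)=[\omega]$ with $\omega$ taming $J$, then $K_X\cdot T=-T(\omega)<0$ for every nonzero $\nu$. So there must be a compact leaf.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
As $g\ge1$, there is a surjection $\pi_1(\Sigma)\to\mathbb Z$. Let $\LL$ be the inverse limit of the associated cyclic covers of degree $2^j$. It is a compact lamination without compact leaves, and it maps to $X$ through $\Sigma$. Let $\nu$ be $1/A$ times the Haar probability measure on the fibre. Then $\nu$ is ergodic and has mass one, $T=[\Sigma]/A$, and
$$\operatorname{ind}(\nu)=\frac{2(g-1-K_X\cdot\Sigma)}A\ge2a .$$
Theorem \ref{thm:index} gives $\Sigma^2\ge cA^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gromov}]
The Gauss curvature of $\Sigma_k$ is bounded, so $g_k=O(A_k)$ by the Gauss--Bonnet formula. If $\Sigma_k$ is embedded, adjunction then gives $\Sigma_k^2=2g_k-2-K_X\cdot\Sigma_k=O(A_k)$, which is $o(A_k^2)$.

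In general, if $\Sigma_k^2=o(A_k^2)$, Theorem \ref{thm:curves} shows that for every $a>0$ we eventually have $g_k-1-K_X\cdot\Sigma_k<aA_k$. The last assertion follows by dividing the inequality $\|[\Sigma_k]\|_1\le4g_k-4$ (see \cite{Gro}) by $A_k$.
\end{proof}

\begin{oss}\label{oss:limit}
The curvature bound cannot be dropped from Theorem \ref{thm:curves}. On an elliptic K3 surface with fibre class $F$ and a very ample class $H$, smooth curves in the class $kF+H$ have area, genus and self-intersection all comparable to $k$. For a sequence of them converging to a current made of fibres, the genus is concentrated at smaller and smaller scales. Whether the inequality $\|\alpha\|_1\le4K_X\cdot\alpha$ of Corollary \ref{cor:gromov} survives this kind of concentration is not decided here.
\end{oss}

\end{document}
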